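\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Decay of correlations in random-field $O(N)$ models\\ up to dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $O(N)$-symmetric spin systems on $\bbZ^d$, $2\le d\le4$, in an
isotropic Gaussian random field. The interaction need only be continuous and
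may have infinite range. At every positive temperature and every positive field
strength, we prove that the averaged spin-spin correlation at separation $x$ is
at most an inverse power of $\norm{x}$ if $d\le3$, and at most
$C/\log\norm{x}$ if $d=4$.

The same estimates bound the mean square magnetization of a box of side $L$ by
$L^{-(4-d)+o(1)}$ if $d\le3$ and by $C/\log L$ if $d=4$. For $d=3,4$ these are
the rates given by the variational theory of the Bragg glass. In dimension
four, the best earlier bound was an inverse power of $\log\log L$.
\end{abstract}

\noindent\textbf{Keywords:} Random field -- continuous symmetry -- decay of
correlations -- Imry--Ma phenomenon -- Bragg glass

\tableofcontents

\section{Introduction, statement of results}

\subsection{Setting and earlier results}

Fix $N\ge2$. A configuration assigns a unit vector $S_x\in\bbR^N$ to every
$x\in\bbZ^d$. Its energy in a finite set $\Lambda$, in the external field
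$h=(h_x)$, is
\begin{equation}\label{eq:H}
H_{\Lambda,h}(S)=-\sum_{\{x,y\}\cap\Lambda\ne\varnothing}U_{xy}(S_x\cdot S_y)
-\sum_{x\in\Lambda}h_x\cdot S_x .
\end{equation}
The vectors $h_x\in\bbR^N$ are independent centered Gaussians with covariance
$\lambda^2I$, where $\lambda>0$. Their law and expectation are written $\bbP$
and $\bbE$. The inverse temperature is absorbed in $U$ and $\lambda$. The usual
random-field $O(N)$ model has $U_{xy}(s)=\beta s$ for nearest neighbors and
$U_{xy}=0$ otherwise.

The measure $\mu^{\bar S}_{\Lambda,h}$ has density proportional to
$e^{-H_{\Lambda,h}}$ with respect to the uniform measure on the spins in
$\Lambda$, the other spins being frozen to $\bar S$. The free measure
$\mu_{\Lambda,h}$ is obtained by keeping only the pairs
$\{x,y\}\subset\Lambda$ in~\eqref{eq:H}. Infinite-volume Gibbs measures are
defined, for each $h$, by the DLR equations, and thermal averages are denoted
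by $\langle\cdot\rangle$. A \emph{stationary state} is a translation-invariant
law of the pair $(h,S)$ under which $h$ has law $\bbP$ and the conditional law
of $S$ given $h$ is a Gibbs measure. For translation-invariant interactions,
limits of periodic boundary conditions provide examples.

\medskip
Without the field, the critical dimension is two. There the absence of
magnetization~\cite{Mermin} is complemented by the algebraic bound of McBryan
and Spencer~\cite{MS} on $\langle S_0\cdot S_x\rangle$. Ioffe, Shlosman and
Velenik~\cite{ISV} obtained such a bound for non-smooth interactions of finite
range, and Gagnebin and Velenik~\cite{GV} for non-smooth interactions of
infinite range.

Larkin~\cite{Larkin} and Imry and Ma~\cite{IM} argued that a random field
raises the critical dimension to four. Aizenman and Wehr~\cite{AW} proved that
the magnetization does vanish for $d\le4$. The question then arises of finding
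the counterpart of the McBryan--Spencer bound in dimensions three and four.

There are precise predictions. For $N=2$, at weak disorder and low temperature,
the model is expected to be a \emph{Bragg glass}, with slowly decaying
correlations; see~\cite{Feldman} for a review. For $2<d<4$, the variational
computation of Giamarchi and Le~Doussal~\cite{GLD} gives
$\bbE\langle S_0\cdot S_x\rangle\approx\norm{x}^{-(4-d)}$. For $d=4$, that of
Chitra, Giamarchi and Le~Doussal~\cite{CGL} gives $(\log\norm{x})^{-1}$. In
both papers, a renormalization group calculation multiplies the exponent by
$\pi^2/9\approx1.1$.

The closest rigorous work is that of Dario, Harel and Peled~\cite{DHP}. They
bound the magnetization of a box of side $L$, uniformly in the boundary
condition, by a small inverse power of $L$ for $d\le3$ and by an inverse power
of $\log\log L$ for $d=4$. Both~\cite{AW} and~\cite{DHP} expand the interaction
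to second order, and both concern spatial averages of the spins. Such
information controls Ces\`aro means of $\bbE\langle S_0\cdot S_x\rangle$ over
$x$, but not its individual values. For $d=3,4$ we know of no earlier proof
that these values tend to zero at all temperatures and field strengths, even
for the usual model. The much sharper results for the planar random-field
Ising model~\cite{AP,DX,AHP} rest on monotonicity, which is not available here.

\subsection{Assumptions and results}

Throughout, $d\in\{2,3,4\}$ and $\norm{x}$ is the supremum norm on $\bbZ^d$. A
\emph{box of side $L$} is a translate of $\Lambda_L=\{1,\dots,L\}^d$. We make
two assumptions.\footnote{The letters $C,c$ denote positive constants that may
change from line to line. They, and the meaning of ``$L$ large'', may depend on
$d,N,\lambda,\alpha,J$, on the modulus of continuity in \textbf{A2}, and on
fixed exponents such as $\epsilon$, but on nothing else.}
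\begin{itemize}
\item[\textbf{A1.}] For some $\alpha>d+2$ and $J<\infty$, one has
$|U_{xy}|\le J\norm{x-y}^{-\alpha}$ for all $x\ne y$.
\item[\textbf{A2.}] The functions $\norm{x-y}^{\alpha}U_{xy}$ are
equicontinuous on $[-1,1]$.
\end{itemize}
Given $\epsilon>0$, set
\[
r(L)=\begin{cases}
L^{-(4-d)/8+\epsilon}&\text{if }d=2,3,\\
1/\log L&\text{if }d=4.
\end{cases}
\]
Our main theorem answers the question above.

\begin{theorem}\label{thm:main}
Assume \textbf{A1} and \textbf{A2}, and let $\epsilon>0$. There is a constant
$C$ such that, in every stationary state,
\begin{equation}\label{eq:stationary}
\bigl|\bbE\langle S_0\cdot S_x\rangle\bigr|\le C\,r(\norm{x}),
\qquad \norm{x}\ge2 .
\end{equation}
More generally, let $\norm{x}=L\ge2$ and let $B$ be a box of side $L$. With
$\bbP$-probability at least $1-e^{-L^{d-1}}$, all infinite-volume Gibbs
measures $\mu$ satisfy
\begin{equation}\label{eq:quenched}
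\Bigl|\frac1{|B|}\sum_{y\in B}\langle S_y\cdot S_{y+x}\rangle_\mu\Bigr|
\le C\,r(L).
\end{equation}
\end{theorem}

\begin{remark}
The assumptions cover $U_{xy}=J_{xy}f$ for any continuous $f$ and any couplings
with $|J_{xy}|\le C\norm{x-y}^{-\alpha}$. The couplings may have either sign and
need not be translation invariant. In~\eqref{eq:quenched}, the separation $x$
is fixed and only the base point is averaged.
\end{remark}

\begin{remark}
If the Bragg glass predictions are correct, the form of these bounds cannot be
improved, and for $d=4$ the power of the logarithm is within ten percent of the
true one. The exponent $1/8$ in dimension three falls short of the prediction.
Theorem~\ref{thm:block} reaches the variational exponent $1$ for block averages.
\end{remark}

The proof occupies Section~\ref{sec:main}. It starts from the method
of~\cite{GV}, which builds on~\cite{ISV}. One writes the interaction as a
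regular part plus a small nonnegative remainder, expands the remainder into the
edges of a subcritical long-range percolation, and applies a spin wave that is
constant on each cluster. We use this to show that the logarithm of the
partition function is convex, up to a quadratic error, \emph{jointly} in the
field and in a local rotation of the field (Proposition~\ref{prop:convex}).
Apart from a crude bound on boundary effects, nothing else about the
interaction is used.

Three arguments then exploit this inequality. For $d\le3$, we randomize the
orientation of the field in sub-boxes, as in~\cite{IM,AW,DHP}, but through a
rotation adapted to the sample. Adapted deformations were used for hard disks
by Richthammer~\cite{Richthammer}. Ours is Minty's parametrization~\cite{Minty}
of a monotone map, and its Jacobian is controlled by a volume comparison of
Alexandrov--Bakelman--Pucci type. For $d=4$, we combine inequalities of
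Bogoliubov~\cite{Mermin} and Schwartz--Soffer~\cite{SS} type into a recursion
between scales. Finally, to pass from one box to two, we show that the set of
mean magnetization profiles is small in the sense of Chatterjee and
Dembo~\cite{CD} and Eldan~\cite{Eldan}.

\subsection{A result on block magnetizations}

For a box $B$ of side $L$, let $M_B=|B|^{-1}\sum_{x\in B}S_x$. The Imry--Ma
argument compares the field energy $|M_B|L^{d/2}$ with the cost $L^{d-2}$ of a
spin wave, which suggests that $|M_B|^2$ is at most of order $L^{-(4-d)}$. The
estimates behind Theorem~\ref{thm:main} confirm this, and give a logarithmic
bound in the marginal case.

\begin{theorem}\label{thm:block}
Assume \textbf{A1} and \textbf{A2}, and let $B$ be a box of side $L\ge2$.
\begin{enumerate}
\item[(i)] Let $d\in\{2,3\}$ and $\epsilon>0$. Under the free measure of any
finite $\Lambda\supset B$, and in any stationary state,
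\begin{equation}\label{eq:block3}
\bbE\langle|M_B|^2\rangle\le C L^{-(4-d)+\epsilon}.
\end{equation}
Moreover, almost surely, all infinite-volume Gibbs measures $\mu$ satisfy
\begin{equation}\label{eq:block3all}
\limsup_{R\to\infty}\frac1{|\Lambda_R|}\sum_{y\in\Lambda_R}
\langle|M_{y+\Lambda_L}|^2\rangle_\mu\le CL^{-(4-d)+\epsilon}.
\end{equation}
\item[(ii)] Let $d=4$. With $\bbP$-probability at least $1-e^{-L^3}$,
\[
\sup_{\bar S}\,\langle|M_B|^2\rangle^{\bar S}_{B,h}\le\frac{C}{\log L}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (ii) replaces $\log\log L$ by $\log L$ in the four-dimensional bound
of~\cite{DHP}. By part (i), if a stationary state in dimension three satisfies
$\bbE\langle S_0\cdot S_x\rangle=\norm{x}^{-\eta+o(1)}$, then $\eta\ge1$. The
variational value of the Bragg glass exponent is thus a rigorous lower bound.
\end{remark}

\subsection{Open problems}

\begin{itemize}
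\item Does~\eqref{eq:stationary} hold in dimension three with
$\norm{x}^{-1+\epsilon}$ on the right-hand side?
\item We prove no lower bounds. The best power of the logarithm that is valid
for all models in dimension four should lie between $1$ and $\pi^2/9$, and it
remains to be identified.
\item Faster decay is expected for particular models, for instance the usual
model with $d=2$ or with $N$ large. Our method does not distinguish between
these cases and the Bragg glass.
\item The Gaussian law of the field is used repeatedly. We do not know whether
the same rates hold for fields of fixed length and uniform direction.
\end{itemize}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

A \emph{field} on a finite set $\Lambda$ is an element of $(\bbR^N)^\Lambda$.
We write $g\cdot v=\sum_xg_x\cdot v_x$, $\norm{g}_2^2=g\cdot g$ and
$\norm{g}_\infty=\max_x|g_x|$. Let $P_\Lambda(h)$ be the logarithm of the
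partition function of the free measure, and let
\[
m_\Lambda(h)=\nabla P_\Lambda(h)=\langle S\rangle_{\Lambda,h},\qquad
\Psi_\Lambda(g)=\bbE\bigl[P_\Lambda(h+g)-P_\Lambda(h)\bigr],\qquad
\nu_\Lambda=\bbE\,\mu_{\Lambda,h}.
\]
The functions $P_\Lambda$ and $\Psi_\Lambda$ are smooth, convex and invariant
under global orthogonal maps. Their gradients have $\norm{\cdot}_\infty$-norm
at most $1$. Since $\Psi_\Lambda(0)=0$, convexity gives
\begin{equation}\label{eq:Psiconvex}
\Psi_\Lambda(g)\le\nabla\Psi_\Lambda(g)\cdot g=\bbE\,m_\Lambda(h+g)\cdot g .
\end{equation}

We first reduce the theorem to an estimate on two independent boxes.

\begin{lemma}\label{lem:compare}
Let $B,B'$ be disjoint boxes of side $L$. Under any infinite-volume Gibbs
measure for the field $h$, the law of the spins in $B\cup B'$ is at most
$e^{CL^{d-1}}\mu_{B,h}\otimes\mu_{B',h}$. The law of the spins in $B$ is also
at most $e^{CL^{d-1}}\mu_{B,h}$ under $\mu^{\bar S}_{B,h}$, and under
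$\mu_{\Lambda,h+g}$ if $\Lambda\supset B$ and $\norm{g}_\infty\le1/L$.
\end{lemma}
\begin{proof}
Condition on all other spins. The conditional energy differs from the energy of
the free boxes by at most $CL^{d-1}$, because
$\sum_{x\in B,\,y\notin B}\norm{x-y}^{-\alpha}\le
dL^{d-1}\sum_{z\ne0}\norm{z}^{1-\alpha}$ and $\sum_{x\in B}|g_x|\le L^{d-1}$.
\end{proof}

Let $x$ and $B$ be as in the theorem. The box $B'=B+x$ is disjoint from $B$.
Write $S$ and $S'$ for the configurations in these two boxes, both indexed by
$B$. We shall prove that, for $L$ large,
\begin{equation}\label{eq:target}
\nu_B\otimes\nu_{B'}\bigl(|S\cdot S'|>C\,r(L)|B|\bigr)\le e^{-L^{d-1}\log L}.
\end{equation}
This is enough. Indeed, the fields in $B$ and $B'$ are independent, so that
$\nu_B\otimes\nu_{B'}=\bbE[\mu_{B,h}\otimes\mu_{B',h}]$. By Markov's inequality
and Lemma~\ref{lem:compare}, outside a set of fields of probability
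$e^{-L^{d-1}}$, every Gibbs measure gives the event in~\eqref{eq:target}
probability at most $e^{-L^{d-1}(\log L-C)}$. As $|S\cdot S'|\le|B|$, this
proves~\eqref{eq:quenched} for $L$ large. The remaining values of $L$ are
covered by enlarging $C$. Taking the expectation in a stationary state
gives~\eqref{eq:stationary}.

\subsection{The cost of a spin wave}

Let $e_1,\dots,e_N$ be the standard basis of $\bbR^N$. Let $\Omega$ be the
antisymmetric matrix with $\Omega e_1=e_2$, $\Omega e_2=-e_1$ and
$\Omega e_a=0$ for $a>2$. For $\theta\in\bbR^\Lambda$, set
$(R_\theta h)_x=e^{\theta_x\Omega}h_x$. For deterministic $\theta$, the map
$R_\theta$ preserves $\bbP$. Products such as $\theta\Omega h$ are taken site
by site.

\begin{proposition}\label{prop:convex}
There is $K:\bbZ^d\to[0,\infty)$ with $\sum_zK(z)\norm{z}^2\le C$ such that,
for every finite $\Lambda$, all fields $h,g$ and all $\theta\in\bbR^\Lambda$,
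\begin{equation}\label{eq:convex}
P_\Lambda\bigl(R_\theta(h+g)\bigr)\ge
P_\Lambda(h)+m_\Lambda(h)\cdot(g+\theta\Omega h)-\norm{g}_2^2-\calE_h(\theta),
\end{equation}
where
\[
\calE_h(\theta)=\sum_{x,y\in\Lambda}(1+|h_x|)\,K(x-y)\,(\theta_x-\theta_y)^2 .
\]
\end{proposition}

Put $p(t)=P_\Lambda(R_{t\theta}(h+tg))-P_\Lambda(h)$. The linear term
in~\eqref{eq:convex} is $p'(0)$, so we need a lower bound on $p(1)-p'(0)$.

\subsubsection{Warm-up: smooth interactions}

Suppose that $|U_{xy}'|+|U_{xy}''|\le C\norm{x-y}^{-\alpha}$. The substitution
$S\to R_{t\theta}S$ changes the pair terms by
\[
\Delta_\theta(t)=\sum_{\{x,y\}\subset\Lambda}
\Bigl[U_{xy}\bigl(S_x\cdot e^{t(\theta_y-\theta_x)\Omega}S_y\bigr)
-U_{xy}(S_x\cdot S_y)\Bigr],
\]
and Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Delta_\theta(1)-\Delta_\theta'(0)\ge
-C\sum_{\{x,y\}\subset\Lambda}\norm{x-y}^{-\alpha}(\theta_x-\theta_y)^2 .
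\end{equation}
This substitution shows that $p(t)=\log\langle e^{\Phi(t)}\rangle_{\Lambda,h}$
with $\Phi(t)=\Delta_\theta(t)+t\,g\cdot S$. Since $\Phi(0)=0$, we have
$p'(0)=\langle\Phi'(0)\rangle$, and by Jensen's inequality
\begin{equation}\label{eq:jensen}
p(1)-p'(0)\ge\langle\Phi(1)-\Phi'(0)\rangle .
\end{equation}
Together with~\eqref{eq:taylor}, this proves the proposition for such
interactions.

\subsubsection{General case}

We now follow~\cite{ISV,GV}. Let $\pi(z)=\epsilon_0\norm{z}^{-\alpha}$ for
$z\ne0$ and $\pi(0)=0$, where $\epsilon_0$ is such that $\sum_z\pi(z)=1/2$. By
\textbf{A1} and \textbf{A2}, we can mollify $U_{xy}$ and subtract a constant to
obtain
\[
U_{xy}=\tilde U_{xy}+u_{xy},\qquad
|\tilde U_{xy}'|+|\tilde U_{xy}''|\le C\norm{x-y}^{-\alpha},\qquad
0\le u_{xy}\le\pi(x-y).
\]
Consider the probability measure on pairs $(S,A)$, where $A$ is a set of edges
$\{x,y\}\subset\Lambda$, with weight
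\[
\exp\Bigl\{\sum_{\{x,y\}\subset\Lambda}\tilde U_{xy}(S_x\cdot S_y)
+h\cdot S\Bigr\}
\prod_{\{x,y\}\in A}\bigl(e^{u_{xy}(S_x\cdot S_y)}-1\bigr).
\]
Its normalizing constant is $e^{P_\Lambda(h)}$ and its first marginal is
$\mu_{\Lambda,h}$. We keep the notation $\langle\cdot\rangle$ for it. Given
$S$, the edges belong to $A$ independently, with probabilities
$1-e^{-u_{xy}}\le\pi(x-y)$.

Let $\theta^A_x$ be the value of $\theta$ at the lexicographically first vertex
of the cluster of $x$ in $(\Lambda,A)$, and let $\delta_x=\theta_x-\theta^A_x$.
With the function $G$ of Lemma~\ref{lem:perco} in the appendix,
\begin{equation}\label{eq:delta}
\langle\delta_x^2\rangle\le\sum_{y\in\Lambda}G(x-y)(\theta_x-\theta_y)^2 .
\end{equation}
For each $A$ we substitute $S\to R_{t\theta^A}S$. Since $\theta^A$ is constant
on clusters, the product over $A$ is unchanged. Therefore
$p(t)=\log\langle e^{\Phi(t)}\rangle$, now with
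\[
\Phi(t)=\tilde\Delta_{\theta^A}(t)+\bigl(R_{t\delta}(h+tg)-h\bigr)\cdot S ,
\]
where $\tilde\Delta$ is defined from $\tilde U$. Again $\Phi(0)=0$,
and~\eqref{eq:jensen} holds. We use~\eqref{eq:taylor} together with
\begin{gather*}
(\theta^A_x-\theta^A_y)^2\le3\delta_x^2+3(\theta_x-\theta_y)^2+3\delta_y^2,\\
\bigl|e^{\delta_x\Omega}(h_x+g_x)-h_x-g_x-\delta_x\Omega h_x\bigr|
\le\tfrac12|h_x|\delta_x^2+|g_x||\delta_x|
\le|g_x|^2+(1+|h_x|)\delta_x^2 .
\end{gather*}
The result is
\[
\Phi(1)-\Phi'(0)\ge-\norm{g}_2^2
-C\sum_{\{x,y\}\subset\Lambda}\norm{x-y}^{-\alpha}(\theta_x-\theta_y)^2
-C\sum_{x\in\Lambda}(1+|h_x|)\delta_x^2 .
\]
By~\eqref{eq:delta}, Proposition~\ref{prop:convex} holds with $K=C(\pi+G)$.
\qed

\subsection{Linear functions of the spins}

The function $\Psi_B$ controls linear functions of the spins, with an error
probability far smaller than the surface factor in Lemma~\ref{lem:compare}.

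\begin{lemma}\label{lem:tail}
For every box $B$, every deterministic field $g$ on $B$ and every $u\in(0,1]$,
\[
\nu_B\bigl(g\cdot S>\Psi_B(g)+2u|B|\bigr)\le2e^{-cu^2|B|}.
\]
\end{lemma}
\begin{proof}
The variable $\log\langle e^{g\cdot S}\rangle_{B,h}=P_B(h+g)-P_B(h)$ has mean
$\Psi_B(g)$ and is a $2|B|^{1/2}$-Lipschitz function of $h$.
By~\eqref{eq:conc}, it exceeds $\Psi_B(g)+u|B|$ with probability at most
$e^{-u^2|B|/(8\lambda^2)}$. When it does not, Markov's inequality bounds the
$\mu_{B,h}$-probability of the event by $e^{-u|B|}$.
\end{proof}

Let $t>0$. Conditionally on $S'$, apply the lemma with $g=\pm tS'$ and
$u=L^{-1/2}\log L$. Outside an event of $\nu_B\otimes\nu_{B'}$-probability
$4\exp(-cL^{d-1}\log^2L)$, we obtain
\begin{equation}\label{eq:overlap}
\frac{|S\cdot S'|}{|B|}\le
\max_{\pm}\frac{\Psi_B(\pm tS')}{t|B|}+\frac{2\log L}{t\sqrt L}.
\end{equation}
To prove~\eqref{eq:target}, it remains to bound the first term on the right for
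a suitable $t$.

\subsection{Dimensions two and three}

In this subsection $d\in\{2,3\}$. We consider the following data: a finite set
$\Lambda$, a box $B$ of side $L$, and deterministic fields $g,v$ on $\Lambda$
with
\[
\norm{g}_\infty\le L^{-d/2},\qquad\norm{v}_\infty\le1,\qquad
v=0\text{ outside }B .
\]
An event is \emph{overwhelming} if it fails with probability at most
$Ce^{-L^c}$, uniformly in $L$ and in the data. An exponent $b$ is
\emph{admissible} if the event $\{|m_\Lambda(h+g)\cdot v|\le L^b\}$ is
overwhelming. Set $b_0=3d/2-2$, and note that $d/2\le b_0<d$.

\begin{proposition}\label{prop:three}
Every $b>b_0$ is admissible.
\end{proposition}

This follows from a rule that improves an admissible exponent.

\begin{lemma}\label{lem:step}
Let $b>b_0$ be admissible and let $\kappa\in(0,1)$. Then every
\[
b'>\max\bigl\{(1-\kappa)b+\kappa d/2,\ b_0+3d\kappa\bigr\}
\]
is admissible.
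\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
The exponent $d$ is admissible, and so is any number larger than an admissible
one. Suppose that the infimum $b_*$ of the admissible exponents exceeds $b_0$.
Choose $\kappa\in(0,1)$ with $b_0+3d\kappa<b_*$. Since $b_*>d/2$, we can then
choose $b>b_*$ with $(1-\kappa)b+\kappa d/2<b_*$. This contradicts
Lemma~\ref{lem:step}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We may take $L$ large. Fix $\epsilon>0$, and write $P=P_\Lambda$ and
$m=m_\Lambda$.

\smallskip\noindent
\textsc{Step 1: Rotations of sub-boxes.}
Let $\ell=\lceil L^{1-\kappa}\rceil$. Tile $\bbZ^d$ by a grid of boxes of side
$\ell$, and sort the tiles into $2^d$ classes according to the parities of
their grid coordinates. Two tiles of one class are at distance more than
$\ell$. Split $v$ according to these classes and to its $N$ components. By
orthogonal invariance, it is enough to bound $m(h+g)\cdot v$ from above when
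\[
v=v_1+\dots+v_n,\qquad 1\le n\le CL^{\kappa d},
\]
where $v_j$ is parallel to $e_1$ and supported in $B_j$, and $B_1,\dots,B_n$
are the tiles of one class that meet $B$.

Let $B^+$ be the set of sites within distance $2L$ of $B$. As
$\norm{g\one_{B^+}}_2^2\le5^d$, inequality~\eqref{eq:CM} allows us to assume
that $g=0$ on $B^+$. For the rest of this proof, $h$ denotes the total field
$h+g$ and $\bbP$ denotes its law.

The function $\phi_j(x)=(1-\operatorname{dist}(x,B_j)/\ell)_+$ equals $1$ on
$B_j$, and vanishes on the other $B_i$ and outside $B^+$. For $\psi\in\bbR^n$,
let $T_\psi=R_{\sum_j\psi_j\phi_j}$. These maps preserve $\bbP$, they satisfy
$T_\psi T_{\psi'}=T_{\psi+\psi'}$, and
\begin{equation}\label{eq:Tv}
T_\psi v=\sum_{j=1}^n\bigl(\cos\psi_j\,v_j+\sin\psi_j\,\Omega v_j\bigr).
\end{equation}
The two quantities
\[
k=k(h)=1+\sum_{j=1}^n\calE_h(\phi_j),\qquad
\Sigma=\Sigma(h)=\sum_{x\in B^+\cap\Lambda}|h_x|
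\]
are invariant under every $T_\psi$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:k}
\calE_h\Bigl(\sum_j\psi_j\phi_j\Bigr)\le k|\psi|^2 .
\end{equation}
Telescoping along a lattice path gives
$\sum_x(\phi_j(x+z)-\phi_j(x))^2\le C\norm{z}^2\ell^{d-2}$. Hence $k-1$ is a
linear combination of the variables $1+|h_x|$, with nonnegative coefficients of
total mass at most $Cn\ell^{d-2}$. By Jensen's inequality,
$\bbE\exp\{ck/(n\ell^{d-2})\}\le C$. So the event
$\{k\le L^\epsilon n\ell^{d-2}\}$ is overwhelming. The event
$\{\Sigma\le L^{d+1}\}$ is overwhelming too, by a union bound over $B^+$.

\smallskip\noindent
\textsc{Step 2: Independent phases cancel.}
Let $\gamma$ denote the centered Gaussian law on $\bbR^n$ with covariance
$(\log L)^2I$, and also its density. Let $\delta=L^{-d/2}$ and
\[
W(h,\psi)=P(h+\delta T_\psi v)-P(h),\qquad
\mathcal A=\bigl\{(h,\psi):W(h,\psi)>\delta L^\epsilon\sqrt n\,\ell^b\bigr\}.
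\]
We claim that
\begin{equation}\label{eq:indep}
(\bbP\otimes\gamma)(\mathcal A)\le Ce^{-L^c}.
\end{equation}
Since $b$ is admissible and $L^{-d/2}\le\ell^{-d/2}$, the $2n$ numbers
$|m(h)\cdot v_j|$ and $|m(h)\cdot\Omega v_j|$ are at most $\ell^b$ on an
overwhelming event. Fix $h$ in this event. By~\eqref{eq:Tv}, under $\gamma$ the
variable $m(h)\cdot T_\psi v$ is a sum of $n$ independent terms bounded by
$2\ell^b$. Its mean is $e^{-(\log L)^2/2}\,m(h)\cdot v\le1$. By Hoeffding's
inequality, the event
$\{m(h)\cdot T_\psi v\le L^\epsilon\sqrt n\,\ell^b\}$ is overwhelming under
$\bbP\otimes\gamma$. We have $\norm{\delta T_\psi v}_2\le1$. By~\eqref{eq:CM},
applied at fixed $\psi$, the event remains overwhelming when $m(h)$ is replaced
by $m(h+\delta T_\psi v)$. Convexity of $P$ gives
$W(h,\psi)\le\delta\,m(h+\delta T_\psi v)\cdot T_\psi v$, and~\eqref{eq:indep}
follows.

\smallskip\noindent
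\textsc{Step 3: A rotation adapted to the sample.}
Define
\[
F_h(\psi)=P(T_\psi h)+k|\psi|^2,\qquad \mathsf H(h)=\frac1{nk}D^2F_h(0).
\]
By the group property and the invariance of $k$, we have
$D^2F_h(\psi)=nk\,\mathsf H(T_\psi h)$. Proposition~\ref{prop:convex} with
$g=0$, together with~\eqref{eq:k}, shows that $\mathsf H$ is positive
semidefinite at every field. Thus $F_h$ is convex. The map
\[
Y_h(\psi)=\psi+\frac{\nabla F_h(\psi)-\nabla F_h(0)}{nk}
\]
is the gradient of a smooth, strongly convex function, so it is a
diffeomorphism of $\bbR^n$. From $Y_h(\psi)\cdot\psi\ge|\psi|^2$ we get
$|Y_h(\psi)|\ge|\psi|$.

Let $y$ have law $\gamma$ and be independent of $h$, and set
\[
\hat\psi=Y_h^{-1}(y),\qquad\hat h=T_{\hat\psi}h .
\]
This choice keeps $F_h(\hat\psi)$ close to the tangent plane at the origin.
Indeed, by convexity,
\[
F_h(\hat\psi)-F_h(0)-\nabla F_h(0)\cdot\hat\psi
\le\bigl(\nabla F_h(\hat\psi)-\nabla F_h(0)\bigr)\cdot\hat\psi
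=nk\,(y-\hat\psi)\cdot\hat\psi\le nk|y|^2 .
\]
On the other hand, Proposition~\ref{prop:convex} with $g=\delta v$ and
$\theta=\sum_j\hat\psi_j\phi_j$ gives
\[
P(\hat h+\delta T_{\hat\psi}v)\ge
F_h(0)+\delta\,m(h)\cdot v+\nabla F_h(0)\cdot\hat\psi-1-k|\hat\psi|^2 .
\]
Subtracting $P(\hat h)=F_h(\hat\psi)-k|\hat\psi|^2$, we arrive at
\begin{equation}\label{eq:coupling}
\delta\,m(h)\cdot v\le W(\hat h,\hat\psi)+1+nk|y|^2 .
\end{equation}

\smallskip\noindent
\textsc{Step 4: The law of $(\hat h,\hat\psi)$.}
Let $D(h)=\det(I+\mathsf H(h))$. Given $h$, the vector $\hat\psi$ has density
$\gamma(Y_h(\psi))D(T_\psi h)$, which is at most $\gamma(\psi)D(T_\psi h)$.
Since $T_\psi$ preserves $\bbP$, every measurable $f\ge0$ satisfies
\begin{equation}\label{eq:law}
\bbE f(\hat h,\hat\psi)\le\int\bbE\bigl[f(h,\psi)D(h)\bigr]\gamma(\psi)\,\dd\psi .
\end{equation}
Here and below, $\bbP$ and $\bbE$ also average over $y$ where it occurs.

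We need a moment of $D$ of order larger than one. The map
\[
\psi\longmapsto\psi+\frac{6}{nk}\nabla F_h(\psi)
=\Bigl(1+\frac{12}n\Bigr)\psi+\frac6{nk}\nabla_\psi P(T_\psi h)
\]
is injective, with Jacobian $\det(I+6\mathsf H(T_\psi h))$. Each partial
derivative of $\psi\mapsto P(T_\psi h)$ is bounded by $\Sigma$. The image of
$[-R,R]^n$ therefore lies in a cube of half-side $(1+12/n)R+6\Sigma$. Compare
the volumes, take expectations using the invariance of $\bbP$, and let
$R\to\infty$. This gives
\begin{equation}\label{eq:det}
\bbE\det(I+6\mathsf H)\le
\lim_{R\to\infty}\bbE\Bigl(1+\frac{12}n+\frac{6\Sigma}R\Bigr)^n\le e^{12}.
\end{equation}

The second derivatives of $\psi\mapsto P(T_\psi h)$ at the origin are
\[
\Cov_{\Lambda,h}\bigl(\phi_i\Omega h\cdot S,\ \phi_j\Omega h\cdot S\bigr)
+m(h)\cdot\phi_i\phi_j\Omega^2h ,
\]
and they are bounded by $\Sigma^2+\Sigma$. On $\{\Sigma\le L^{d+1}\}$, every
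eigenvalue $s\ge0$ of $\mathsf H$ thus satisfies
$1+s\le3+\Sigma+\Sigma^2\le L^{2d+3}$. Let $\eta=1/((2d+3)\log L)$. In this
range the derivative of $(1+s)^{1+\eta}$ is at most $2e<6$, so that
$(1+s)^{1+\eta}\le1+6s$. By~\eqref{eq:det},
\[
\bbE\bigl[D^{1+\eta}\one_{\{\Sigma\le L^{d+1}\}}\bigr]\le e^{12}.
\]
Recall that $\Sigma(\hat h)=\Sigma(h)$. From~\eqref{eq:law} and H\"older's
inequality,
\[
\bbP\bigl((\hat h,\hat\psi)\in\mathcal A\bigr)\le
\bbP(\Sigma>L^{d+1})+e^{12}\,(\bbP\otimes\gamma)(\mathcal A)^{\eta/(1+\eta)} .
\]
As $1/\eta$ is only logarithmic in $L$, it follows from~\eqref{eq:indep} that
the event $\{(\hat h,\hat\psi)\notin\mathcal A\}$ is overwhelming.

\smallskip\noindent
\textsc{Step 5: Conclusion.}
The event $\{|y|^2\le L^\epsilon n\}$ is overwhelming as well.
By~\eqref{eq:coupling}, on an overwhelming event,
\begin{align*}
m(h)\cdot v&\le L^\epsilon\sqrt n\,\ell^b
+L^{d/2}\bigl(1+L^{2\epsilon}n^3\ell^{d-2}\bigr)\\
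&\le CL^{(1-\kappa)b+\kappa d/2+\epsilon}+CL^{b_0+3d\kappa+2\epsilon}.
\end{align*}
Since $\epsilon$ is arbitrary, the lemma is proved.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:target} for $d\le3$]
Take $t=L^{-d/8}$ and $\ell=\lfloor L^{1/4}\rfloor$, so that
$t\le\ell^{-d/2}$. A field $v$ on $B$ with $\norm{v}_\infty\le1$ is the sum of
its restrictions to at most $C(L/\ell)^d$ disjoint boxes of side $\ell$. Apply
Proposition~\ref{prop:three} to each of these, with $\Lambda=B$ and $g=tv$.
By~\eqref{eq:Psiconvex},
\[
\frac{\Psi_B(tv)}{t|B|}\le\frac{\bbE\,m_B(h+tv)\cdot v}{|B|}
\le C\ell^{\,b_0+\epsilon-d}\le CL^{-(4-d)/8+\epsilon}.
\]
This applies to $v=\pm S'$. The last term in~\eqref{eq:overlap} equals
$2L^{-(4-d)/8}\log L$, and~\eqref{eq:target} follows.
\end{proof}

\subsection{Dimension four}

Now $d=4$. For real $L\ge2$, define
\[
\varrho(L)=\sup\Bigl\{\frac{\norm{\nabla\Psi_\Lambda(g)}_2^2}{|\Lambda|}\ :\
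\Lambda\text{ a box of side at least }L,\ \norm{g}_\infty\le\frac1L\Bigr\}.
\]
This function is nonincreasing and at most $1$. Let $B$ be a box of side at
least $R\ge2$, let $\norm{v}_\infty\le1$, and let $u\in(0,1]$.
Lemma~\ref{lem:tail} with $g=\pm v/R$, combined with~\eqref{eq:Psiconvex},
gives
\begin{equation}\label{eq:linear}
\nu_B\Bigl(|v\cdot S|>\sqrt{\varrho(R)|B|}\,\norm{v}_2+2uR|B|\Bigr)
\le4e^{-cu^2|B|}.
\end{equation}

\subsubsection{The response to a weak deterministic field}

\begin{proposition}\label{prop:four}
For all $L\ge2$, one has $\varrho(L)\le C/\log L$.
\end{proposition}

\begin{proof}
Let $L$ be large, and let $\Lambda$ and $g$ be as in the definition of
$\varrho(L)$. Set
\[
\bar m=\nabla\Psi_\Lambda(g),\qquad w=\Omega\bar m,\qquad
\rho=\norm{w}_2^2/|\Lambda| .
\]
After permuting the coordinates of $\bbR^N$, we may assume that
$\rho\ge\norm{\bar m}_2^2/(N|\Lambda|)$. We shall show that
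\begin{equation}\label{eq:recursion}
\rho^2\log L\le C\varrho(L^{1/32})+CL^{-1/32}.
\end{equation}
This is clear if $\rho<L^{-1/32}$, so we assume that $\rho\ge L^{-1/32}$. Let
$\ell=\lceil L^{1/4}\rceil$, and consider wave vectors $q\in\bbR^4$ with
$L^{-1/2}\le|q|\le1/\ell$.

\smallskip\noindent
\textsc{Step 1: The susceptibility is large.}
Let $\theta_x$ be $\cos(q\cdot x)$ or $\sin(q\cdot x)$. For $s>0$, put
$\varphi=\theta\,(sw-\Omega g)$. Then, as $t\to0$,
\[
R_{t\theta}(g+t\varphi)=g+ts\,\theta w
+t^2\theta^2\bigl(s\,\Omega w-\tfrac12\Omega^2g\bigr)+O(t^3).
\]
Apply Proposition~\ref{prop:convex} with $(h+g,t\varphi,t\theta)$ in place of
$(h,g,\theta)$, and take the expectation. Since $R_{t\theta}h$ has the law of
$h$, there is a number $\tau$ such that, for all real $t$,
\[
\Psi_\Lambda\bigl(R_{t\theta}(g+t\varphi)\bigr)\ge\Psi_\Lambda(g)+\tau t
-t^2\bigl(\norm{\varphi}_2^2+C|q|^2|\Lambda|\bigr).
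\]
The two sides agree at $t=0$. Their first derivatives there must then agree as
well, and we may compare the coefficients of $t^2$. Using
$\bar m_x\cdot\Omega w_x=-|w_x|^2$,
$\norm{\varphi}_2^2\le2(s^2+L^{-2})|\Lambda|$ and $1/L\le|q|^2$, we find
\[
\frac{s^2}2D^2\Psi_\Lambda(g)[\theta w,\theta w]+2s^2|\Lambda|
\ge s\sum_{x\in\Lambda}\theta_x^2|w_x|^2-C|q|^2|\Lambda| .
\]
Let $\chi(q)$ be the sum of $|\Lambda|^{-1}D^2\Psi_\Lambda(g)[\theta w,\theta w]$
over the two choices of $\theta$. Adding the two inequalities gives
$s^2(\chi(q)/2+4)\ge s\rho-C_1|q|^2$. With $s=2C_1|q|^2/\rho$, this becomes
$\chi(q)/2+4\ge\rho^2/(4C_1|q|^2)$. Since $\rho^2/|q|^2\ge L^{7/16}$ is large,
\begin{equation}\label{eq:bogoliubov}
\chi(q)\ge c\rho^2/|q|^2 .
\end{equation}

\smallskip\noindent
\textsc{Step 2: Long waves carry much weight.}
Let $Z_x=w_x\cdot S_x$ for $x\in\Lambda$ and $Z_x=0$ otherwise, and let
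$\hat Z(q)=\sum_xZ_xe^{\mathrm iq\cdot x}$. In the rest of this proof,
$\langle\cdot\rangle=\langle\cdot\rangle_{\Lambda,h+g}$. By~\eqref{eq:IBP} and
the Cauchy--Schwarz inequality,
\[
|\Lambda|\chi(q)\le\lambda^{-1}\norm{w}_2
\bigl(\bbE\langle|\hat Z(q)|^2\rangle\bigr)^{1/2}.
\]
With~\eqref{eq:bogoliubov}, this yields
$\bbE\langle|\hat Z(q)|^2\rangle\ge c|\Lambda|\rho^3/|q|^4$.

For a box $B$ of side $\ell$, let $Z_B=|B|^{-1}\sum_{x\in B}Z_x$. The Fourier
transform of $|B|^{-1}\one_B$ has modulus at least $c$ on $\{|q|\le1/\ell\}$.
Summing over all boxes of side $\ell$ in $\bbZ^4$ and using Plancherel's
identity, we get
\begin{equation}\label{eq:lower}
\sum_B\bbE\langle Z_B^2\rangle\ge
c|\Lambda|\rho^3\int_{L^{-1/2}\le|q|\le1/\ell}\frac{\dd q}{|q|^4}
\ge c|\Lambda|\rho^3\log L .
\end{equation}

\smallskip\noindent
\textsc{Step 3: A smaller scale limits this weight.}
We always have $|Z_B|\le1$. At most $C\ell|\Lambda|/L$ of the boxes $B$ meet
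both $\Lambda$ and its complement. For $B\subset\Lambda$, we use
Lemma~\ref{lem:compare}, and~\eqref{eq:linear} with $v=w\one_B$, $R=L^{1/32}$
and $u=L^{-1/16}$. As $u^2|B|\ge\ell^{7/2}$, we obtain
\[
\bbE\langle Z_B^2\rangle\le
2\varrho(R)\frac{\norm{w\one_B}_2^2}{|B|}+8L^{-1/16}+4e^{C\ell^3-c\ell^{7/2}}.
\]
There are at most $|\Lambda|$ such boxes, and each site lies in at most $|B|$
of them. Therefore
\[
\sum_B\bbE\langle Z_B^2\rangle\le
|\Lambda|\bigl(2\rho\,\varrho(L^{1/32})+CL^{-1/16}\bigr).
\]
Comparing with~\eqref{eq:lower} and dividing by $\rho\ge L^{-1/32}$
proves~\eqref{eq:recursion}.

\smallskip\noindent
\textsc{Step 4: The recursion.}
Let $z(L)=\varrho(L)\log L$. Taking the supremum over $\Lambda$ and $g$
in~\eqref{eq:recursion}, we find $C_2$ and $L_0\ge2^{32}$ such that
\[
z(L)^2\le C_2\bigl(z(L^{1/32})+1\bigr),\qquad L\ge L_0 .
\]
Let $\bar z=\max\{\log L_0,2C_2\}$. Then $z\le\bar z$ on $[2,L_0]$. If
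$L\ge L_0$ and $z(L^{1/32})\le\bar z$, then $z(L)^2\le2C_2\bar z\le\bar z^2$.
By induction, $z\le\bar z$ on $[2,\infty)$.
\end{proof}

\subsubsection{From one box to two}

Inserted directly in~\eqref{eq:overlap}, Proposition~\ref{prop:four} would give
the rate $(\log L)^{-1/2}$. The box $B'$ supplies a second factor of the same
size.

\begin{proof}[Proof of~\eqref{eq:target} for $d=4$]
Let $t=L^{-1/4}$ and
\[
\calG=\bigl\{\nabla\Psi_B(g):\norm{g}_\infty\le t\bigr\}.
\]
This is a deterministic set of fields. Each $v\in\calG$ satisfies
$\norm{v}_\infty\le1$ and $\norm{v}_2^2\le\varrho(L^{1/4})|B|$.
By~\eqref{eq:Psiconvex},
\begin{equation}\label{eq:supG}
\Psi_B(\pm tS')\le t\sup_{v\in\calG}|v\cdot S'| .
\end{equation}

We first show that $\calG$ has a small net. Let $\xi$ be an independent copy of
$h$. For $v=\nabla\Psi_B(g)\in\calG$, convexity and the bound
$\norm{\nabla\Psi_B}_\infty\le1$ give
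\[
\sqrt t\;v\cdot\xi\le\Psi_B(g+\sqrt t\,\xi)-\Psi_B(g)
\le\Psi_B(\sqrt t\,\xi)+2t|B| .
\]
Since $h+\sqrt t\,\xi$ has the law of $\sqrt{1+t}\,h$,
\[
\bbE\Psi_B(\sqrt t\,\xi)=\bbE\bigl[P_B(\sqrt{1+t}\,h)-P_B(h)\bigr]
\le t\sum_{x\in B}\bbE|h_x|\le Ct|B| .
\]
Hence $\bbE\sup_{v\in\calG}v\cdot\xi\le C\sqrt t\,|B|$. Let $\calN$ be a
maximal subset of $\calG$ whose points are at mutual
$\norm{\cdot}_2$-distance at least $L^{-1/16}|B|^{1/2}$. By Sudakov's
inequality~\eqref{eq:sudakov},
\[
\log|\calN|\le CtL^{1/8}|B|=CL^{-1/8}|B| .
\]

Now apply~\eqref{eq:linear} in the box $B'$ to each $v\in\calN$, with
$R=L^{1/64}$ and $u=L^{-1/32}$. For $L$ large, the union of the exceptional
events has $\nu_{B'}$-probability at most
$4|\calN|\exp(-cL^{-1/16}|B|)\le\exp(-L^{7/2})$. Every point of $\calG$ is
within distance $L^{-1/16}|B|^{1/2}$ of $\calN$, and $\norm{S'}_2=|B|^{1/2}$.
Outside that union we therefore have, by Proposition~\ref{prop:four},
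\[
\sup_{v\in\calG}\frac{|v\cdot S'|}{|B|}\le
\sqrt{\varrho(L^{1/64})\,\varrho(L^{1/4})}+2L^{-1/64}+L^{-1/16}
\le\frac C{\log L}.
\]
Insert this in~\eqref{eq:supG} and then in~\eqref{eq:overlap}, whose last term
is $2L^{-1/4}\log L$. This proves~\eqref{eq:target}, and with it
Theorem~\ref{thm:main}.
\end{proof}

\section{Proof of Theorem~\ref{thm:block}}

\paragraph{Part (i).}
Let $\Lambda\supset B$ be finite, let $v=e_a\one_B$ with $1\le a\le N$, and let
$b=b_0+\epsilon/2$. Proposition~\ref{prop:three} with $g=0$, together with the
bound $|m_\Lambda\cdot v|\le L^d$, gives
$\bbE(m_\Lambda(h)\cdot v)^2\le CL^{2b}$. By~\eqref{eq:IBP},
\[
\bbE\Var_{\Lambda,h}(v\cdot S)\le CL^{d/2+b}\le CL^{2b}.
\]
Add these two bounds, sum over $a$, and divide by $L^{2d}$. Since
$2b-2d=d-4+\epsilon$, this proves~\eqref{eq:block3} for the free measures.

To reach all Gibbs measures we perturb the interaction. Fix $L$, and for
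$R\ge L$ set
\[
Q_R=\sum_{y\in\Lambda_R}|M_{y+\Lambda_L}|^2,\qquad t=L^{-\alpha},\qquad
X_R=\log\bigl\langle e^{tQ_R}\bigr\rangle_{\Lambda_{R+L},h}.
\]
Up to an additive constant, $Q_R$ is a sum of terms $J'_{xz}S_x\cdot S_z$ over
pairs in $\Lambda_{R+L}$, where $0\le J'_{xz}\le2$, and $J'_{xz}=0$ if
$\norm{x-z}\ge L$. For $0\le s\le t$, adding $sQ_R$ to the exponent of the
Gibbs weight thus yields an interaction that satisfies \textbf{A1} and
\textbf{A2} uniformly in $s$, $L$ and $R$. The variable $X_R$ is the integral
over $s\in[0,t]$ of the thermal average of $Q_R$ for this interaction. By the
case already proved,
\[
\bbE X_R\le Ct|\Lambda_R|L^{-(4-d)+\epsilon}.
\]
Moreover, $X_R$ is a $2|\Lambda_{R+L}|^{1/2}$-Lipschitz function of $h$.
By~\eqref{eq:conc} and the Borel--Cantelli lemma, almost surely
$X_R\le\bbE X_R+R^{d-1/4}$ for all large $R$. For any Gibbs measure $\mu$,
Jensen's inequality and Lemma~\ref{lem:compare} give
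\[
t\langle Q_R\rangle_\mu\le\log\langle e^{tQ_R}\rangle_\mu\le X_R+CR^{d-1}.
\]
Dividing by $t|\Lambda_R|$ and letting $R\to\infty$ proves~\eqref{eq:block3all}.
In a stationary state,
$\bbE\langle|M_B|^2\rangle=\bbE\langle Q_R\rangle/|\Lambda_R|$ for every $R$.
Since $Q_R\le|\Lambda_R|$, inequality~\eqref{eq:block3} follows
from~\eqref{eq:block3all} and Fatou's lemma.

\paragraph{Part (ii).}
We may take $L$ large. Apply~\eqref{eq:linear} to the fields $v=e_a\one_B$,
with $R=L^{1/8}$ and $u=L^{-1/4}$. By Proposition~\ref{prop:four},
\[
\nu_B\bigl(|M_B|^2>C/\log L\bigr)\le4Ne^{-cL^{7/2}}.
\]
By Markov's inequality and Lemma~\ref{lem:compare}, outside a set of fields of
probability $e^{-L^3}$, this event has probability at most
$4Ne^{CL^3-cL^{7/2}}$ under every $\mu^{\bar S}_{B,h}$. As $|M_B|\le1$, the
claim follows. \qed

\appendix
\section{Appendix}

\subsection{A percolation estimate}

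\begin{lemma}\label{lem:perco}
Let $\pi:\bbZ^d\to[0,1]$ be even, with $\sum_z\pi(z)=1/2$ and
$\sum_z\pi(z)\norm{z}^2<\infty$, and let $G=\sum_{j\ge1}\pi^{*j}$. Then
$\sum_zG(z)\norm{z}^2<\infty$. If the edges $\{x,y\}$ are open independently,
with probabilities at most $\pi(x-y)$, then two distinct sites $x,y$ are
connected with probability at most $G(x-y)$.
\end{lemma}
\begin{proof}
The expected number of open self-avoiding paths with $j$ edges from $x$ to $y$
is at most $\pi^{*j}(x-y)$, which gives the second claim. From
$\norm{z_1+\dots+z_j}^2\le j\sum_i\norm{z_i}^2$ we get
\[
\sum_z\pi^{*j}(z)\norm{z}^2\le j^2\,2^{1-j}\sum_z\pi(z)\norm{z}^2,
\]
and the right-hand side is summable in $j$.
\end{proof}

\subsection{Some Gaussian estimates}

Here $h$ is a centered Gaussian vector with covariance $\lambda^2I$ in a
finite-dimensional Euclidean space. The first two inequalities are classical;
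see~\cite[Theorems~5.6 and~13.4]{BLM}. If $f$ is $a$-Lipschitz, then
\begin{equation}\label{eq:conc}
\bbP\bigl(f(h)>\bbE f(h)+s\bigr)\le e^{-s^2/(2\lambda^2a^2)},\qquad s>0 .
\end{equation}
If the points of a finite set $\calN$ are at mutual distance at least $a$, then
\begin{equation}\label{eq:sudakov}
\lambda a\sqrt{\log|\calN|}\le C\,\bbE\max_{v\in\calN}v\cdot h ,
\end{equation}
where $C$ is universal.

For deterministic $g$, the density of the law of $h+g$ with respect to that of
$h$ has second moment $e^{\norm{g}_2^2/\lambda^2}$. By the Cauchy--Schwarz
inequality, every Borel set $\mathcal A$ satisfies
\begin{equation}\label{eq:CM}
\bbP(h+g\in\mathcal A)\le
e^{\norm{g}_2^2/(2\lambda^2)}\,\bbP(h\in\mathcal A)^{1/2}.
\end{equation}

Finally, let $g,v$ be deterministic fields on $\Lambda$. Gaussian integration
by parts, followed by the Cauchy--Schwarz inequality, gives
\begin{equation}\label{eq:IBP}
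\begin{split}
D^2\Psi_\Lambda(g)[v,v]=\bbE\Var_{\Lambda,h+g}(v\cdot S)
&=\lambda^{-2}\,\bbE\bigl[(h\cdot v)\,(m_\Lambda(h+g)\cdot v)\bigr]\\
&\le\lambda^{-1}\norm{v}_2\,\bigl(\bbE(m_\Lambda(h+g)\cdot v)^2\bigr)^{1/2}.
\end{split}
\end{equation}
This is the inequality of Schwartz and Soffer~\cite{SS}.

\end{document}
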